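\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}
\renewcommand\theassumption{A\arabic{assumption}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{\bf Sharp Metric Cotype in Negative-Type, Doubling and Planar Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Metric cotype extends Rademacher cotype to spaces without linear structure. Naor asked whether doubling spaces, and the Heisenberg group in particular, have metric cotype 2. Ding, Lee and Peres asked the same for every space that threshold-embeds into Hilbert space, a class that includes planar graphs. We answer both questions affirmatively, with the smallest possible order $m\asymp\sqrt n$ of the scaling parameter. The same conclusion holds for every metric space of negative type. All of these follow from one theorem: it suffices that, at each scale, a bounded kernel of negative type separates near pairs from far pairs by a fixed gap, however small. The proof turns a map on the discrete torus into a field of local probability laws, uses the mean pairwise distance of each law to select a scale, and expresses Hilbertian covariances at that scale through pairwise distances. For $\lambda$-doubling spaces we obtain the cotype constant $O(\sqrt{\log\lambda})$, which is optimal. We also give a version for cotype $q>2$.
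\end{abstract}

\section{Introduction}

Type and cotype compare a random sum of vectors with its summands, and they govern much of the local geometry of Banach spaces. Planar graphs, nilpotent groups and most spaces of random objects have no such sums. \citet{MN08} found a formulation of cotype that involves only distances. A metric space $(X,d)$ has \emph{metric cotype $q$} with constant $\Gamma$ if for every $n$ there is an even $m$ such that every $f:\Z_m^n\to X$ satisfies
\begin{equation}\label{eq_cotype}
\sum_{j=1}^n\E\, d\bigl(f(x+\tfrac m2e_j),f(x)\bigr)^q\leq\Gamma^qm^q\,\E\, d\bigl(f(x+\varepsilon),f(x)\bigr)^q .
\end{equation}
Here $x\in\Z_m^n$ and $\varepsilon\in\{-1,0,1\}^n$ are independent and uniform, and $e_1,\ldots,e_n$ are the coordinate vectors. For Banach spaces, this property is equivalent to Rademacher cotype $q$. The scaling parameter $m$ must be at least $n^{1/q}/\Gamma$, and the cotype is called \emph{sharp} if one can take $m=O(n^{1/q})$. The sharp form is the one that obstructs coarse and uniform embeddings.

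The known proofs of \eqref{eq_cotype} rest on averaging in the target. \citet{MN08} obtained the sharp form for $K$-convex Banach spaces of cotype $q$. For general Banach spaces of cotype $q$, \citet{GMN11} obtained $m=O(n^{1+1/q})$ and showed that their linear smoothing scheme cannot reach the sharp order. \citet{EMN19} proved the sharp form for metric spaces with uniformly convex barycenters, such as Hadamard spaces. These results leave out some basic examples. \citet[Section~4]{Naor12} asked whether all doubling spaces have metric cotype 2, and singled out the Heisenberg group. \citet[Section~1]{DLP13} proved that a space which threshold-embeds into Hilbert space has Markov type 2. In search of a nonlinear Kwapie\'n theorem, they asked whether such a space also has metric cotype 2, which would cover both planar and doubling metrics. To our knowledge, these questions have remained open even with no restriction on $m$.

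We answer them using distance identities that have a counterpart in the analysis of object-valued time series. \citet{SXS26} measure dependence in a space of negative type by the trace of a covariance operator of the Hilbert-embedded process. They observe that this trace is the mean distance between independent copies minus the mean distance between the dependent ones. The embedding and the centering go back to \citet{Sch38} and \citet{Lyons13}. Like \citet{SXS26}, we get second-order information from first moments of distances, with no mean in the original space. We apply two classical cases of this identity, the energy-distance and variance formulas, to the law of $f$ on a single cell of the torus. The first shows that a displacement of this law which is large relative to its own mean pairwise distance must move its Hilbertian mean. The second bounds the sum of the squared velocities of that mean over all $n$ directions.

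A fixed embedding does not suffice. Applying the Hilbertian case of \eqref{eq_cotype} to the embedding of $(X,\sqrt d)$ controls only the first moment of $d$. Applying it to a threshold embedding gives one bound for each scale, and these bounds are not summable. We therefore let the scale vary over the torus, in proportion to the local mean pairwise distance. A long displacement is cut into pieces of the local size, and only three dyadic scales are charged at any one point.

The paper makes three contributions:
\begin{itemize}
\item We prove sharp metric cotype 2 under a gap condition at every scale (Theorem~\ref{thm_gap}). The condition holds for spaces of negative type, for spaces that threshold-embed into Hilbert space, and for spaces with locality-sensitive hashing at all scales. This settles the questions of Naor and of Ding, Lee and Peres.
\item We show that the worst metric cotype 2 constant of a $\lambda$-doubling space has order $\sqrt{\log\lambda}$ (Theorem~\ref{thm_doub} and Proposition~\ref{prop_sharp}).
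\item We show that sharp metric cotype $q$ passes from a $K$-convex Banach space of cotype $q$ to the metric spaces that embed into it one scale at a time (Theorem~\ref{thm_banach}).
\end{itemize}
The first result includes $L_1$, which is not $K$-convex. We understand that a 2026 preprint, which we have not been able to consult, treats $L_1$ by a nonlinear smoothing of cuts, and we claim no priority for that case. Our results do not reduce to it, since spaces of negative type and doubling spaces need not embed bi-Lipschitzly into $L_1$ \citep{KV15,CK10}.

Section~\ref{sec_gap} records the distance identities and introduces the gap condition. Section~\ref{sec_main} develops the local-scale argument and states the main theorems. Section~\ref{sec_sharp} shows that the bounds are optimal, and Section~\ref{sec_conc} concludes. All proofs are given in the supplementary material at the end of the paper.

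\section{Pairwise distances and gap embeddings}\label{sec_gap}

\subsection{Preliminaries}

Throughout, $(X,d)$ is a metric space, $q\geq2$, and $C$ denotes an absolute constant whose value may change. All probability measures on $X$ are finitely supported. For two such measures and $z\in X$, put
\begin{equation*}
a_\mu(z)=\int d(z,u)\,d\mu(u),\qquad \Delta(\mu,\nu)=\iint d\,d\mu\,d\nu,\qquad W(\mu)=\Bigl(\iint d^q\,d\mu\,d\mu\Bigr)^{1/q}.
\end{equation*}
The \emph{mean pairwise distance} of $\mu$ is $D(\mu)=\Delta(\mu,\mu)=\int a_\mu\,d\mu$. Jensen's inequality gives $D(\mu)\leq\|a_\mu\|_{L_q(\mu)}\leq W(\mu)$. Integrating the triangle inequality shows that $\Delta$ satisfies the triangle inequality and that
\begin{equation}\label{eq_tri}
|d(z,z')-\Delta(\mu,\nu)|\leq a_\mu(z)+a_\nu(z'),\qquad z,z'\in X.
\end{equation}
For a map $\psi$ from $X$ to a normed space, write $\bar\psi(\mu)=\int\psi\,d\mu$. For $f:\Z_m^n\to X$ and an integer $t\geq1$, define
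\begin{equation*}
\mathsf A_t(f)=\Bigl(\sum_{j=1}^n\E\,d\bigl(f(x+te_j),f(x)\bigr)^q\Bigr)^{1/q},\qquad
\mathsf E(f)=\Bigl(\E\,d\bigl(f(x+\varepsilon),f(x)\bigr)^q\Bigr)^{1/q}.
\end{equation*}
Thus \eqref{eq_cotype} reads $\mathsf A_{m/2}(f)\leq\Gamma m\,\mathsf E(f)$.

A kernel $\kappa$ on $X$ is of \emph{negative type} if $\kappa(u,v)=\|\psi(u)-\psi(v)\|^2$ for some map $\psi$ into a Hilbert space. By \citet{Sch38}, this agrees with the usual definition through quadratic forms. We write $\Delta_\kappa$ and $D_\kappa$ for $\Delta$ and $D$ computed with $\kappa$ in place of $d$.

\begin{lemma}[Covariances from pairwise distances]\label{lem_trace}
Let $\kappa(u,v)=\|\psi(u)-\psi(v)\|^2$ be of negative type. If $F$ and $F'$ both have law $\mu$, with any joint distribution, then
\begin{equation}\label{eq_trace}
2\,\E\bigl\langle\psi(F)-\bar\psi(\mu),\psi(F')-\bar\psi(\mu)\bigr\rangle=D_\kappa(\mu)-\E\,\kappa(F,F').
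\end{equation}
In particular, $\E\|\psi(F)-\bar\psi(\mu)\|^2=D_\kappa(\mu)/2$, and for any $\mu,\nu$,
\begin{equation}\label{eq_energy}
\|\bar\psi(\mu)-\bar\psi(\nu)\|^2=\Delta_\kappa(\mu,\nu)-\tfrac12D_\kappa(\mu)-\tfrac12D_\kappa(\nu).
\end{equation}
\end{lemma}

The lemma is known. Identity \eqref{eq_trace} is the trace identity of \citet[Proposition~1]{SXS26}, and \eqref{eq_energy} is the energy-distance formula \citep{SR13,Lyons13}. The subtraction in \eqref{eq_energy} cancels any constant level of $\kappa$ on near pairs. This is why an arbitrarily small gap is enough below.

\subsection{A gap condition at every scale}

\begin{definition}\label{def_gap}
Let $K\geq1$ and $\theta\in(0,1]$. The space $X$ has a \emph{$(K,\theta)$-gap} if for every $\tau>0$ there are a kernel $\kappa_\tau:X\times X\to[0,1]$ of negative type and a number $c_\tau\in[0,1-\theta]$ such that
\begin{equation*}
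d(u,v)\leq\tau\ \Longrightarrow\ \kappa_\tau(u,v)\leq c_\tau,\qquad
d(u,v)\geq K\tau\ \Longrightarrow\ \kappa_\tau(u,v)\geq c_\tau+\theta .
\end{equation*}
\end{definition}

No continuity is required, and kernels at different scales need not be related. The condition is a variant of the threshold maps that \citet{AKR18} use to study sketching. We illustrate it with three classes of spaces.

\begin{example}[Negative type]\label{ex_neg}
The metric $d$ is itself of negative type. This holds for $L_p$ with $1\leq p\leq2$, for round spheres and for real hyperbolic spaces \citep[Theorem~3.6]{Meckes13}.
\end{example}

\begin{example}[Threshold embeddings]\label{ex_thr}
The space $X$ \emph{$K_0$-threshold-embeds} into a Banach space $Y$, where $K_0\geq1$, if for every $s>0$ there is a $1$-Lipschitz map $h_s:X\to Y$ with $\|h_s(u)-h_s(v)\|\geq s/K_0$ whenever $d(u,v)\geq s$. In this example $Y$ is a Hilbert space. Weighted planar graphs admit such embeddings with an absolute constant \citep{Rao99}. So do doubling spaces, weighted graphs excluding a fixed minor, and spaces of finite Assouad--Nagata dimension, with constants depending on the respective parameters \citep[Section~3.3]{DLP13}.
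\end{example}

\begin{example}[Locality-sensitive hashing]\label{ex_lsh}
Fix $K\geq1$ and $0\leq p_2<p_1\leq1$. For every $\tau>0$ there is a random map $H_\tau$ from $X$ to a countable set such that $\Pp\{H_\tau(u)=H_\tau(v)\}$ is at least $p_1$ when $d(u,v)\leq\tau$ and at most $p_2$ when $d(u,v)\geq K\tau$ \citep{IM98}.
\end{example}

\begin{proposition}\label{prop_examples}
The spaces in Examples~\ref{ex_neg}, \ref{ex_thr} and~\ref{ex_lsh} have a $(4,1/3)$-gap, a $(2K_0,1/3)$-gap and a $(K,p_1-p_2)$-gap, respectively.
\end{proposition}

\section{Sharp cotype inequalities}\label{sec_main}

Section~\ref{sub_round} replaces $f$ by a continuous field of local laws. Section~\ref{sub_chain} bounds the displacement of this field under a high-level assumption. Section~\ref{sub_prim} verifies the assumption in three settings and deduces the main theorems.

\subsection{Randomized rounding and local laws}\label{sub_round}

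Regard $f:\Z_m^n\to X$ as a periodic map on $\Z^n$. For $y\in\R^n$, let $b_1,\ldots,b_n$ be independent $\{0,1\}$-valued variables with means
\begin{equation*}
p_j=\sin^2\bigl(\tfrac\pi2(y_j-\lfloor y_j\rfloor)\bigr).
\end{equation*}
Put $\xi(y)=\lfloor y\rfloor+(b_1,\ldots,b_n)$, and let $\mu_y$ be the law of $f(\xi(y))$. We call $\mu_y$ the \emph{local law} at $y$, and we call $y$ \emph{generic} if none of its coordinates is an integer. For independent bits with means $p_j\in(0,1)$, the variables
\begin{equation*}
\chi_j=\frac{b_j-p_j}{\sqrt{p_j(1-p_j)}},\qquad j=1,\ldots,n,
\end{equation*}
are centered and orthonormal.

The sine profile is the classical way to make the Fisher information of a Bernoulli family constant. It also keeps $\xi(y)$ within one cell. A Gaussian kernel would move some coordinates by about $\sqrt{\log n}$, which is too far for our purpose.

\begin{lemma}[Properties of the local laws]\label{lem_round}
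\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every map $\varphi$ from $X$ to a normed space, $y\mapsto\bar\varphi(\mu_y)$ is continuous and is piecewise $C^1$ along coordinate lines, with bounded derivatives. At generic $y$,
\[
\partial_j\bar\varphi(\mu_y)=\pi\,\E\bigl[\chi_j\,\varphi(f(\xi(y)))\bigr].
\]
\item The function $y\mapsto D(\mu_y)$ has the same regularity. At generic $y$,
\[
\Bigl(\sum_{j=1}^n|\partial_jD(\mu_y)|^q\Bigr)^{1/q}\leq2\pi W(\mu_y).
\]
\item If $U$ is uniform on $[0,m)^n$, then $(\E\,W(\mu_U)^q)^{1/q}\leq2\,\mathsf E(f)$.
\end{enumerate}
\end{lemma}

\subsection{Chaining at the local scale}\label{sub_chain}

The following assumption concerns only laws that are concentrated relative to the scale $\tau$. Its parameters are $\alpha\in(0,1]$ and $L,B\geq1$.

\begin{assumption}[Detection and summability at each scale]\label{ass}
For every $\tau>0$ there is a map $\varphi_\tau$ from $X$ to a normed space such that the following hold whenever $D(\mu)\leq\alpha\tau$ and $D(\nu)\leq\alpha\tau$.
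\begin{enumerate}[label=(\alph*)]
\item If $\|\bar\varphi_\tau(\mu)-\bar\varphi_\tau(\nu)\|\leq1$, then $\Delta(\mu,\nu)\leq L\tau$.
\item If $F$ has law $\mu$ and is a function of finitely many independent nondegenerate bits $b_1,\ldots,b_n$, then
\[
\Bigl(\sum_{j=1}^n\bigl\|\E[\chi_j\varphi_\tau(F)]\bigr\|^q\Bigr)^{1/q}\leq B\Bigl(1+\frac{W(\mu)}\tau\Bigr).
\]
\end{enumerate}
\end{assumption}

Fix $\delta>0$, and define the \emph{local scale} $\rho(y)=D(\mu_y)+\delta$. The constant $\delta$ keeps the scale positive and will tend to zero. Let $\mathcal I(y)$ be the set of the three integer powers of $2$ in $[\rho(y)/\alpha,\,8\rho(y)/\alpha)$. For generic $y$, define
\begin{equation}\label{eq_g}
g_j(y)=2|\partial_j\rho(y)|+2\rho(y)\sum_{\tau\in\mathcal I(y)}\|\partial_j\bar\varphi_\tau(\mu_y)\| .
\end{equation}
The first term pays for changes of scale, and the second pays for motion at the current scale.

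\begin{lemma}[Displacement along a coordinate line]\label{lem_line}
Under Assumption~\ref{ass}, for every generic $y$, every $j$ and every $t>0$,
\begin{equation}\label{eq_line}
\Delta(\mu_y,\mu_{y+te_j})\leq\frac{4L}\alpha\Bigl\{2\rho(y+te_j)+\int_0^tg_j(y+se_j)\,ds\Bigr\}.
\end{equation}
Moreover,
\begin{equation}\label{eq_speed}
\Bigl(\sum_{j=1}^ng_j(y)^q\Bigr)^{1/q}\leq16\pi B\{W(\mu_y)+\delta\}.
\end{equation}
\end{lemma}

The set $\mathcal I(y)$ depends on the point but not on the direction. The same three maps therefore serve all $n$ directions at $y$, and no sum over all scales appears in \eqref{eq_speed}. Averaging over $y$ gives the basic inequality.

\begin{proposition}\label{prop_main}
Under Assumption~\ref{ass}, for all integers $n,m,t\geq1$ and every $f:\Z_m^n\to X$,
\begin{equation*}
\mathsf A_t(f)\leq\frac L\alpha\bigl(20\,n^{1/q}+128\pi Bt\bigr)\,\mathsf E(f).
\end{equation*}
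\end{proposition}

\subsection{Geometric sufficient conditions and main results}\label{sub_prim}

We first verify Assumption~\ref{ass} under the gap condition. Part (a) comes from \eqref{eq_energy}. Part (b) comes from Bessel's inequality and the variance formula in Lemma~\ref{lem_trace}.

\begin{theorem}[Sharp cotype under a gap]\label{thm_gap}
Suppose that $X$ has a $(K,\theta)$-gap. Then for all $q\geq2$, all integers $n,m,t\geq1$ and every $f:\Z_m^n\to X$,
\begin{equation*}
\mathsf A_t(f)\leq CK\theta^{-3/2}\,(n^{1/q}+t)\,\mathsf E(f).
\end{equation*}
In particular, \eqref{eq_cotype} holds with $\Gamma=CK\theta^{-3/2}$ for every even $m\geq n^{1/q}$.
\end{theorem}

\begin{corollary}\label{cor_main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every metric space of negative type has sharp metric cotype 2 with an absolute constant.
\item Every metric space that $K_0$-threshold-embeds into Hilbert space has sharp metric cotype 2 with constant $CK_0$.
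\item Weighted planar graphs have sharp metric cotype 2 with an absolute constant. Doubling spaces, including the Heisenberg group, weighted graphs excluding a fixed minor, and spaces of finite Assouad--Nagata dimension have sharp metric cotype 2.
\end{enumerate}
\end{corollary}

Together with \citet[Theorem~1.3]{DLP13}, part (ii) shows that threshold embeddability into Hilbert space implies both Markov type 2 and metric cotype 2. This is one direction of the nonlinear Kwapie\'n theorem considered there.

For $\lambda\geq2$, call $X$ \emph{$\lambda$-doubling} if every closed ball is covered by $\lambda$ closed balls of half its radius. The threshold embeddings of \citet{DLP13} have $K_0=O(\log\lambda)$ for such spaces. We obtain a better cotype constant by rounding to a net and replacing Bessel's inequality with an entropy bound. The combination of Pinsker's inequality and superadditivity of information used for this step is standard; see, e.g., \citet{IMR14}.

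\begin{theorem}[Doubling spaces]\label{thm_doub}
Suppose that $X$ is $\lambda$-doubling. Then for all $q\geq2$, all integers $n,m,t\geq1$ and every $f:\Z_m^n\to X$,
\begin{equation*}
\mathsf A_t(f)\leq C\bigl(n^{1/q}+t\sqrt{\log\lambda}\bigr)\,\mathsf E(f).
\end{equation*}
In particular, \eqref{eq_cotype} holds with $q=2$ and $\Gamma=C\sqrt{\log\lambda}$ for every even $m\geq\sqrt{n/\log\lambda}$.
\end{theorem}

The target of the scale maps may also be a Banach space. Put $q'=q/(q-1)$. The dual $Y^*$ has type $q'$ with constant $T\geq1$ if $\E\|\sum_j\eta_jy_j^*\|^{q'}\leq T^{q'}\sum_j\|y_j^*\|^{q'}$ for all finite sequences in $Y^*$, where the $\eta_j$ are independent random signs. This holds for some $T$ whenever $Y$ is $K$-convex and has cotype $q$ \citep{Pisier82}.

\begin{theorem}[Banach targets]\label{thm_banach}
Let $Y^*$ have type $q'$ with constant $T$, and let $K\geq1$. Suppose that for every $\tau>0$ there is a map $\varphi_\tau:X\to Y$ such that, for all $u,v\in X$,
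\begin{equation}\label{eq_banach}
\|\varphi_\tau(u)-\varphi_\tau(v)\|\leq1+\frac{d(u,v)}\tau,\qquad
d(u,v)\geq K\tau\ \Longrightarrow\ \|\varphi_\tau(u)-\varphi_\tau(v)\|\geq6 .
\end{equation}
Then $\mathsf A_t(f)\leq CK(n^{1/q}+Tt)\,\mathsf E(f)$ for all integers $n,m,t\geq1$ and every $f:\Z_m^n\to X$. In particular, $X$ has sharp metric cotype $q$.
\end{theorem}

\begin{remark}[Scope of Theorem~\ref{thm_banach}]
If $X$ $K_0$-threshold-embeds into $Y$, then \eqref{eq_banach} holds with $\varphi_\tau=h_{6K_0\tau}/\tau$ and $K=6K_0$. If $h:X\to Y$ satisfies $d^\beta/A\leq\|h(u)-h(v)\|\leq d^\beta$ for some $\beta\in(0,1]$ and $A\geq1$, then it holds with $\varphi_\tau=h/\tau^\beta$ and $K=(6A)^{1/\beta}$. Thus it is enough that some snowflake of $X$ embeds into $Y$.
\end{remark}

\section{Optimality of the bounds}\label{sec_sharp}

Two elementary test maps show that the scaling parameter and the doubling constant have the right order. The first is due to \citet[Lemma~2.3]{MN08}, and the second is the usual embedding of the torus in a product of circles.

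\begin{proposition}\label{prop_sharp}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $X$ has at least two points and \eqref{eq_cotype} holds for every $f:\Z_m^n\to X$, then $m\geq n^{1/q}/\Gamma$.
\item For every $\lambda\geq7$ there is a $\lambda$-doubling space whose metric cotype 2 constant is at least $\pi^{-1}\sqrt{\lfloor\log_7\lambda\rfloor}$.
\end{enumerate}
\end{proposition}

Hence the order $n^{1/q}$ of $m$ in Theorems~\ref{thm_gap} and~\ref{thm_banach} cannot be lowered. In Theorem~\ref{thm_doub} with $q=2$, the constant $\sqrt{\log\lambda}$ is optimal up to an absolute factor, and for that constant so is the threshold $\sqrt{n/\log\lambda}$.

\section{Conclusion}\label{sec:conc}\label{sec_conc}

We have shown that spaces of negative type, doubling spaces, planar graphs and all spaces that threshold-embed into Hilbert space have sharp metric cotype 2. The argument needs no barycenter in the target. The mean pairwise distance of a local law selects the scale, and the distance identities supply the orthogonality between directions.

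Two problems remain. (i) We do not settle whether every Banach space of cotype $q$ has sharp metric cotype $q$, as asked by \citet{MN08}. By Proposition~\ref{prop_main}, it would suffice to verify Assumption~\ref{ass} for such spaces. (ii) We have not determined the best dependence on the gap $\theta$ in Theorem~\ref{thm_gap}. A better dependence would sharpen the resulting obstruction to locality-sensitive hashing.

\appendix
\section*{Supplementary Material}

\section{Proofs}

\subsection{Proof of results in Section~\ref{sec_gap}}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem_trace}}]
Let $v=\E\|\psi(F)-\bar\psi(\mu)\|^2$. Expanding the square gives
\[
\E\,\kappa(F,F')=2v-2\,\E\bigl\langle\psi(F)-\bar\psi(\mu),\psi(F')-\bar\psi(\mu)\bigr\rangle .
\]
For independent copies this reads $D_\kappa(\mu)=2v$, and subtraction proves \eqref{eq_trace}.

For \eqref{eq_energy}, choose one of $\mu$ and $\nu$ by a fair coin, and draw $F,F'$ independently from the chosen law. Both variables have law $(\mu+\nu)/2$. Given the coin, their centered images are independent with common mean $\pm\{\bar\psi(\mu)-\bar\psi(\nu)\}/2$. The left side of \eqref{eq_trace} is therefore $\|\bar\psi(\mu)-\bar\psi(\nu)\|^2/2$. The right side is
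\[
\tfrac14D_\kappa(\mu)+\tfrac14D_\kappa(\nu)+\tfrac12\Delta_\kappa(\mu,\nu)-\tfrac12\{D_\kappa(\mu)+D_\kappa(\nu)\}.
\]
Multiplying by two gives \eqref{eq_energy}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop_examples}}]
The kernel $\exp(-\|w-w'\|^2)$ is positive definite on a Hilbert space \citep{Sch38}. Hence, for any Hilbert-valued map $h$, the kernel $1-\exp(-\|h(u)-h(v)\|^2)$ is of negative type and takes values in $[0,1]$. Suppose that $\|h(u)-h(v)\|^2\leq1/2$ when $d(u,v)\leq\tau$, and that $\|h(u)-h(v)\|^2\geq2$ when $d(u,v)\geq K\tau$. Since $e^{-1/2}-e^{-2}>1/3$, this kernel satisfies Definition~\ref{def_gap} at scale $\tau$ with $c_\tau=1-e^{-1/2}$ and $\theta=1/3$.

In Example~\ref{ex_neg}, write $d(u,v)=\|\psi(u)-\psi(v)\|^2$, and take $h=\psi/\sqrt{2\tau}$ and $K=4$. In Example~\ref{ex_thr}, take $h=h_{2K_0\tau}/(\sqrt2\,\tau)$ and $K=2K_0$.

In Example~\ref{ex_lsh}, take $\kappa_\tau(u,v)=\Pp\{H_\tau(u)\neq H_\tau(v)\}$ and $c_\tau=1-p_1$. This kernel is of negative type: map $u$ to $2^{-1/2}$ times the unit vector indexed by $H_\tau(u)$, viewed as an element of $L_2(\Pp;\ell_2)$.
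\end{proof}

\subsection{Proof of results in Section~\ref{sec_main}}

We use repeatedly that, for any vector-valued function $\Phi$ of the bits,
\begin{equation}\label{eq_coef}
\E[\chi_j\Phi]=\sqrt{p_j(1-p_j)}\,\bigl\{\E[\Phi\mid b_j=1]-\E[\Phi\mid b_j=0]\bigr\}.
\end{equation}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem_round}}]
The weights $\Pp\{\xi(y)=k\}$, $k\in\Z^n$, are products of the factors $p_j$ and $1-p_j$ on each closed unit cell. They agree on common faces, because the sine profile runs from $0$ to $1$. Since $f$ takes finitely many values, this gives the stated regularity. Also
\[
\frac{d}{ds}\sin^2\frac{\pi s}2=\pi\sin\frac{\pi s}2\cos\frac{\pi s}2,
\]
so $\partial_jp_j=\pi\sqrt{p_j(1-p_j)}$. Together with \eqref{eq_coef}, this proves (i).

The quantity $D(\mu_y)$ is a symmetric quadratic form in the weights. Thus
\[
\partial_jD(\mu_y)=2\pi\,\E\bigl[\chi_j\,a_{\mu_y}(f(\xi(y)))\bigr].
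\]
By Bessel's inequality, the $\ell_2$ norm of this gradient is at most $2\pi\|a_{\mu_y}\|_{L_2(\mu_y)}\leq2\pi W(\mu_y)$. Since $q\geq2$, the $\ell_q$ norm is no larger, and (ii) follows.

For (iii), let $\xi,\xi'$ be conditionally independent roundings of $U$, and put $\zeta=\xi'-\xi$. The vector $\lfloor U\rfloor$ is uniform and independent of both families of bits. Hence $\xi$ is uniform modulo $m$ and independent of $\zeta$, so
\[
\E\,W(\mu_U)^q=\E\,d\bigl(f(x+\zeta),f(x)\bigr)^q .
\]
The coordinates of $\zeta$ are independent and lie in $\{-1,0,1\}$, with
\[
\Pp(\zeta_j=1)=\Pp(\zeta_j=-1)=\int_0^1\sin^2\frac{\pi s}2\cos^2\frac{\pi s}2\,ds=\frac18 .
\]
Define independent pairs $(\varepsilon_j,\varepsilon_j')$ as follows. Each of $(\pm1,0)$ and $(0,\pm1)$ has probability $1/16$. Each of $(1,-1)$ and $(-1,1)$ has probability $13/48$, and $(0,0)$ has probability $5/24$. Then $\varepsilon$ and $\varepsilon'$ are each uniform on $\{-1,0,1\}^n$, and $\varepsilon+\varepsilon'$ has the law of $\zeta$. The triangle inequality through $f(x+\varepsilon)$ and translation invariance of $x$ prove (iii).
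\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem_line}}]
Write $y_s=y+se_j$. All but finitely many of the points $y_s$, $0\leq s\leq t$, are generic. Set $s_0=0$. Given $s_i<t$, put $\rho_i=\rho(y_{s_i})$, and let $\tau_i$ be the power of $2$ in $[2\rho_i/\alpha,4\rho_i/\alpha)$. Let $s_{i+1}$ be the first $s\in(s_i,t]$ at which
\begin{equation}\label{eq_stop}
|\rho(y_s)-\rho_i|=\rho_i/2\qquad\text{or}\qquad\|\bar\varphi_{\tau_i}(\mu_{y_s})-\bar\varphi_{\tau_i}(\mu_{y_{s_i}})\|=1 ,
\end{equation}
and put $s_{i+1}=t$ if there is no such $s$. By continuity, $s_{i+1}>s_i$, and for $s\in[s_i,s_{i+1}]$ we have $\rho_i/2\leq\rho(y_s)\leq3\rho_i/2$. On this interval it follows that
\[
D(\mu_{y_s})\leq\alpha\tau_i\qquad\text{and}\qquad\tau_i\in\mathcal I(y_s).
\]
The two Banach-valued means in \eqref{eq_stop} differ by at most $1$ at $s=s_{i+1}$. Assumption~\ref{ass}(a) therefore gives
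\begin{equation}\label{eq_piece}
\Delta(\mu_{y_{s_i}},\mu_{y_{s_{i+1}}})\leq L\tau_i\leq4L\rho_i/\alpha .
\end{equation}

Suppose that $s_{i+1}<t$. If the first alternative in \eqref{eq_stop} occurs, then $\rho_i\leq\int_{s_i}^{s_{i+1}}2|\partial_j\rho(y_s)|\,ds$. If the second occurs, then
\[
\rho_i\leq\rho_i\int_{s_i}^{s_{i+1}}\|\partial_j\bar\varphi_{\tau_i}(\mu_{y_s})\|\,ds\leq\int_{s_i}^{s_{i+1}}2\rho(y_s)\|\partial_j\bar\varphi_{\tau_i}(\mu_{y_s})\|\,ds .
\]
In both cases,
\begin{equation}\label{eq_pay}
\rho_i\leq\int_{s_i}^{s_{i+1}}g_j(y_s)\,ds .
\end{equation}
The function $\rho$ is bounded and is at least $\delta$. Only finitely many scales thus occur in \eqref{eq_g}, and $g_j$ is bounded. Since $\rho_i\geq\delta$, \eqref{eq_pay} shows that the construction reaches $t$ after finitely many steps. On the last interval, $\rho_i\leq2\rho(y_t)$. Summing \eqref{eq_piece} by the triangle inequality for $\Delta$, and using \eqref{eq_pay} on all earlier intervals, proves \eqref{eq_line}.

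For \eqref{eq_speed}, abbreviate $\rho=\rho(y)$ and $W=W(\mu_y)$. Every $\tau\in\mathcal I(y)$ satisfies $D(\mu_y)\leq\alpha\tau$ and $\rho\leq\tau$. Lemma~\ref{lem_round}(i) and Assumption~\ref{ass}(b) give
\[
\rho\Bigl(\sum_j\|\partial_j\bar\varphi_\tau(\mu_y)\|^q\Bigr)^{1/q}\leq\pi B(\rho+W)\leq\pi B(2W+\delta).
\]
There are three such $\tau$. By Lemma~\ref{lem_round}(ii) and Minkowski's inequality, the left side of \eqref{eq_speed} is at most $4\pi W+6\pi B(2W+\delta)\leq16\pi B(W+\delta)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop_main}}]
Let $U$ be uniform on $[0,m)^n$ and let $\xi=\xi(U)$. Then $U$ is almost surely generic and $\xi$ is uniform modulo $m$. Since $t$ is an integer, the conditional law of $f(\xi+te_j)$ given $U$ is $\mu_{U+te_j}$. By \eqref{eq_tri},
\begin{equation}\label{eq_three}
d\bigl(f(\xi),f(\xi+te_j)\bigr)\leq a_{\mu_U}(f(\xi))+\Delta(\mu_U,\mu_{U+te_j})+a_{\mu_{U+te_j}}(f(\xi+te_j)).
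\end{equation}
For random variables $h_1,\ldots,h_n$, write $\mathsf N(h_j)=(\sum_j\E|h_j|^q)^{1/q}$. This is a norm, and its value on the left side of \eqref{eq_three} is $\mathsf A_t(f)$. Abbreviate $\mathsf E=\mathsf E(f)$.

All functions of $y$ above are $m$-periodic, and $U+se_j$ is uniform modulo $m$ for every real $s$. By Jensen's inequality and Lemma~\ref{lem_round}(iii), the first and third terms in \eqref{eq_three} each have $\mathsf N$-norm at most $2n^{1/q}\mathsf E$. In the same way,
\[
\mathsf N\bigl(\rho(U+te_j)\bigr)\leq n^{1/q}(2\mathsf E+\delta).
\]
Translation invariance applies to each $j$ separately, so $\mathsf N(g_j(U+se_j))=\mathsf N(g_j(U))$. Minkowski's inequality and \eqref{eq_speed} then give
\[
\mathsf N\Bigl(\int_0^tg_j(U+se_j)\,ds\Bigr)\leq t\,\mathsf N\bigl(g_j(U)\bigr)\leq16\pi Bt\,(2\mathsf E+\delta).
\]
Insert these bounds into \eqref{eq_line} and \eqref{eq_three}, and let $\delta\downarrow0$. We obtain
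\[
\mathsf A_t(f)\leq4n^{1/q}\mathsf E+\frac{4L}\alpha\bigl(4n^{1/q}+32\pi Bt\bigr)\mathsf E .
\]
The claim follows because $L/\alpha\geq1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm_gap}}]
We verify Assumption~\ref{ass} with $\alpha=\theta/6$, $L=2K$ and $B=\sqrt{2/\theta}$. Fix $\tau$, write $\kappa=\kappa_\tau$ and $c=c_\tau$, and let $\psi$ satisfy $\kappa(u,v)=\|\psi(u)-\psi(v)\|^2$. Put $\varphi_\tau=2\psi/\sqrt\theta$. Suppose that $D(\mu),D(\nu)\leq\theta\tau/6$.

By Markov's inequality, two independent samples from $\mu$ are more than $\tau$ apart with probability at most $\theta/6$. The same holds for $\nu$. Since $\kappa\leq1$,
\[
D_\kappa(\mu)\leq c+\theta/6,\qquad D_\kappa(\nu)\leq c+\theta/6 .
\]
Assume that $\Delta(\mu,\nu)>2K\tau$, and let $F\sim\mu$ and $G\sim\nu$ be independent. The variable $a_\mu(F)+a_\nu(G)$ has mean at most $\theta\tau/3$, so it is at most $\tau$ with probability at least $1-\theta/3$. On that event, \eqref{eq_tri} gives $d(F,G)>2K\tau-\tau\geq K\tau$. As $c+\theta\leq1$,
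\[
\Delta_\kappa(\mu,\nu)\geq(c+\theta)(1-\theta/3)\geq c+2\theta/3 .
\]
Now \eqref{eq_energy} yields $\|\bar\psi(\mu)-\bar\psi(\nu)\|^2\geq\theta/2$, that is, $\|\bar\varphi_\tau(\mu)-\bar\varphi_\tau(\nu)\|^2\geq2$. This proves (a) by contraposition.

For (b), the $\chi_j$ are centered and orthonormal. Bessel's inequality and Lemma~\ref{lem_trace} give
\[
\sum_j\|\E[\chi_j\varphi_\tau(F)]\|^2\leq\frac4\theta\,\E\|\psi(F)-\bar\psi(\mu)\|^2=\frac2\theta D_\kappa(\mu)\leq\frac2\theta .
\]
The $\ell_q$ norm is at most the $\ell_2$ norm, so (b) holds. Proposition~\ref{prop_main} gives the stated inequality, and $t=m/2$ gives \eqref{eq_cotype}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor_main}}]
Parts (i) and (ii) follow from Proposition~\ref{prop_examples} and Theorem~\ref{thm_gap} with $q=2$ and $m=2\lceil\sqrt n/2\rceil$. Part (iii) follows from (ii) and the embeddings quoted in Example~\ref{ex_thr}. The Heisenberg group with its Carnot--Carath\'eodory metric is doubling.
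\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm_doub}}]
We verify Assumption~\ref{ass} with $\alpha=1/8$, $L=3$ and $B=\sqrt{12\log\lambda}$. Let $\mathcal N\subset X$ be a maximal set whose distinct points are more than $\tau$ apart. Choose $r:X\to\mathcal N$ with $d(u,r(u))\leq\tau$, and let $\varphi_\tau(u)$ be the unit vector of $\ell_1(\mathcal N)$ indexed by $r(u)$. Then $\bar\varphi_\tau(\mu)$ is the law of $r(F)$ for $F\sim\mu$. Suppose that $D(\mu),D(\nu)\leq\tau/8$.

If $\|\bar\varphi_\tau(\mu)-\bar\varphi_\tau(\nu)\|_1\leq1$, there is a coupling of $F\sim\mu$ and $G\sim\nu$ under which $r(F)=r(G)$ with probability at least $1/2$. By Markov's inequality, $a_\mu(F)+a_\nu(G)\leq\tau$ with probability at least $3/4$. Some outcome has both properties, and for it $d(F,G)\leq2\tau$. Thus \eqref{eq_tri} gives $\Delta(\mu,\nu)\leq3\tau$, which proves (a).

For (b), put $Q=r(F)$. We use $H$ for entropy and $I$ for mutual information, both with natural logarithms; the standard facts below can be found in \citet{CT06}. Choose $o\in X$ with $a_\mu(o)\leq D(\mu)$, so that $\E\,d(o,Q)\leq2\tau$. Let $J$ be the least integer $i\geq0$ with $d(o,Q)\leq2^i\tau$. Because $2^{i-1}\geq i$ for $i\geq1$, we have $J\leq d(o,Q)/\tau$, and so $\E J\leq2$.

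The ball of radius $2^i\tau$ about $o$ is covered by $\lambda^{i+1}$ balls of radius $\tau/2$, and each of these contains at most one point of $\mathcal N$. Hence $H(Q\mid J)\leq\E(J+1)\log\lambda$. Comparison with the distribution $(2^{-i-1})_{i\geq0}$ gives $H(J)\leq\E(J+1)\log2$. Therefore
\[
H(Q)\leq3\log\lambda+3\log2\leq6\log\lambda .
\]
Let $P$ be the law of $Q$, and let $P_{j,0}$ and $P_{j,1}$ be its conditional laws given $b_j=0$ and $b_j=1$. Pinsker's inequality and \eqref{eq_coef} give
\begin{align*}
I(b_j;Q)&\geq\tfrac12p_j\|P_{j,1}-P\|_1^2+\tfrac12(1-p_j)\|P_{j,0}-P\|_1^2\\
&=\tfrac12p_j(1-p_j)\|P_{j,1}-P_{j,0}\|_1^2=\tfrac12\|\E[\chi_j\varphi_\tau(F)]\|_1^2 .
\end{align*}
Since the bits are independent, $\sum_jI(b_j;Q)\leq I((b_1,\ldots,b_n);Q)\leq H(Q)$. Thus
\[
\sum_j\|\E[\chi_j\varphi_\tau(F)]\|_1^2\leq12\log\lambda,
\]
and (b) holds for every $q\geq2$. Proposition~\ref{prop_main} completes the proof.
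\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm_banach}}]
We verify Assumption~\ref{ass} with $\alpha=1$, $L=3K$ and $B=2T$. Integrating the upper bound in \eqref{eq_banach} gives
\begin{equation}\label{eq_dev}
\|\varphi_\tau(z)-\bar\varphi_\tau(\mu)\|\leq1+a_\mu(z)/\tau,\qquad z\in X .
\end{equation}
Suppose that $D(\mu),D(\nu)\leq\tau$, and choose $z,z'$ with $a_\mu(z)\leq\tau$ and $a_\nu(z')\leq\tau$. If $\|\bar\varphi_\tau(\mu)-\bar\varphi_\tau(\nu)\|\leq1$, then \eqref{eq_dev} gives $\|\varphi_\tau(z)-\varphi_\tau(z')\|\leq5$. Hence $d(z,z')<K\tau$, and \eqref{eq_tri} gives $\Delta(\mu,\nu)\leq(K+2)\tau\leq3K\tau$. This proves (a).

For (b), take $y_j^*\in Y^*$ with $\sum_j\|y_j^*\|^{q'}\leq1$. The $\chi_j$ are independent and centered, and $\E|\chi_j|^{q'}\leq1$ because $q'\leq2$. Symmetrization and the type inequality give $(\E\|\sum_j\chi_jy_j^*\|^{q'})^{1/q'}\leq2T$. By H\"older's inequality and \eqref{eq_dev},
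\[
\sum_j\bigl\langle y_j^*,\E[\chi_j\varphi_\tau(F)]\bigr\rangle=\E\Bigl\langle\sum_j\chi_jy_j^*,\ \varphi_\tau(F)-\bar\varphi_\tau(\mu)\Bigr\rangle\leq2T\Bigl(1+\frac{W(\mu)}\tau\Bigr).
\]
The supremum over $(y_j^*)$ yields (b), and Proposition~\ref{prop_main} applies.
\end{proof}

\subsection{Proof of results in Section~\ref{sec_sharp}}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop_sharp}}]
For (i), fix distinct $u,v\in X$, and let the values of $f$ be independent and uniform on $\{u,v\}$. Averaged over $f$, the left side of \eqref{eq_cotype} equals $n\,d(u,v)^q/2$, while the right side is at most $\Gamma^qm^qd(u,v)^q/2$. Hence $n\leq\Gamma^qm^q$.

For (ii), put $n=\lfloor\log_7\lambda\rfloor$ and let $X=\mathbb C^n$ with the maximum norm. A disc is covered by seven discs of half its radius, so $X$ is $7^n$-doubling. For any even $m$, take $f(x)=(e^{2\pi ix_j/m})_{j=1}^n$. With $q=2$, the left side of \eqref{eq_cotype} is $4n$. The right side is at most $\Gamma^2m^2(2\pi/m)^2$. Therefore $\Gamma\geq\sqrt n/\pi$.
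\end{proof}

\end{document}
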